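\documentclass[a4paper,12pt]{amsart}
\usepackage{times,a4wide,amssymb,amsmath,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\OO}{\mathcal O}
\newcommand{\Ss}{\mathcal S}
\newcommand{\XX}{\mathcal X}
\newcommand{\wt}{\widetilde}
\newcommand{\Mb}{\overline{M}}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\pic}{Pic}
\DeclareMathOperator{\alb}{Alb}
\DeclareMathOperator{\eff}{Eff}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
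\newtheorem{notation}[theorem]{Notation}
\newtheorem*{convention}{Conventions}
\newtheorem*{nonumbering}{Theorem}
\newtheorem*{nonumberingc}{Corollary}

\begin{document}

\title{Algebraic cycles and Mori dream Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a Calabi--Yau threefold. By analogy with the Beauville--Voisin theorem on $K3$ surfaces, all intersections of a divisor with a curve are expected to be proportional in the Chow group of $0$--cycles of $X$. We prove this for every Calabi--Yau threefold of Picard number at least $2$ whose effective cone is generated by its extremal rays. This includes all Mori dream Calabi--Yau threefolds of Picard number at least $2$. More precisely, we show that the rational Picard group of such a threefold is spanned by constant cycle surfaces.
\end{abstract}

\maketitle

\section{Introduction}

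Given a smooth complex projective variety $X$, we denote by
\[ A^\ast(X):=CH^\ast(X)\otimes\QQ \]
its rational Chow ring. If $X$ has dimension $n\ge 2$ and trivial canonical bundle, the group $A^n(X)$ is infinite--dimensional in the sense of Mumford. Beauville and Voisin \cite{BV} discovered that on a $K3$ surface the intersection product nevertheless takes its values in a single line of this group. The line is spanned by the class of any point on any rational curve.

For hyperk\"ahler varieties, this discovery led to Beauville's splitting conjecture \cite{Bea}. For Calabi--Yau varieties, the splitting fails already in dimension $3$, because products of two divisors can be homologically trivial without being rationally trivial \cite{Bea}. However, following work of Voisin \cite{Voi}, the statement about $0$--cycles is expected to survive:

\begin{conjecture}\label{conj}
Let $X$ be a simply connected smooth projective variety of dimension $n$, with trivial canonical bundle and with $H^{j,0}(X)=0$ for $0<j<n$. Then the intersection product
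\[ \bigoplus_{0<i<n} A^i(X)\otimes A^{n-i}(X)\ \to\ A^n(X) \]
has one--dimensional image.
\end{conjecture}

This was proven for general Calabi--Yau hypersurfaces in projective space by Voisin \cite{Voi}, and for general Calabi--Yau complete intersections by Fu \cite{Fu}. Bazhov \cite{Baz} treated products of divisors on hypersurfaces in homogeneous varieties, and Laterveer and Vial \cite{LV} treated the varieties of Cynk and Hulek. Each of these proofs starts from a particular construction of $X$, either inside an ambient variety covered by lines or from a product of curves.

In this note we prove conjecture \ref{conj} for a large class of threefolds that is defined intrinsically. Let $\eff(X)\subset\pic(X)\otimes\RR$ be the convex cone generated by the effective divisors.

\begin{nonumbering}[=theorem \ref{main}]
Let $X$ be a Calabi--Yau threefold of Picard number at least $2$. Assume that $\eff(X)$ is generated by its extremal rays (for instance, that $X$ is a Mori dream space). Then there is a class $o_X\in A^3(X)$ such that $A^1(X)$ is spanned by surfaces all of whose points have class $o_X$. In particular,
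\[ A^1(X)\cdot A^2(X)=\QQ\, o_X\ .\]
\end{nonumbering}

According to the Kawamata--Morrison cone conjecture, every Calabi--Yau threefold with a finite group of birational automorphisms should be a Mori dream space.

The proof rests on a dichotomy. If every extremal ray contains a surface with trivial Albanese kernel, we conclude by a Lefschetz argument (section \ref{slef}). If not, some flop of $X$ has a pencil of $K3$ surfaces with only mild degenerations, and we spread out the rational curves of the fibres over the pencil (section \ref{sfib}). The difficulty is to show that the resulting surfaces account for the class of a fibre. To this end we use the WDVV relation in families, as introduced by Pandharipande and Yin \cite{PY}. It expresses the classes of these surfaces as sums over Noether--Lefschetz fibres. We then show, using the Yau--Zaslow formula and Green's density argument, that the normalized sums grow at least logarithmically in the degree of the curves.

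As on a $K3$ surface, the result holds with integer coefficients and the distinguished class is detected by rational curves:

\begin{nonumberingc}[=corollary \ref{cor}]
Let $X$ be as in the theorem. There is a point $x_0\in X$ with the following properties.

\noindent
(i) Every point on a rational curve in $X$ is rationally equivalent to $x_0$.

\noindent
(ii) For every divisor $D$ and every $1$--cycle $C$, one has $D\cdot C=\deg(D\cdot C)\,[x_0]$ in $CH_0(X)$.
\end{nonumberingc}

Conjecture \ref{conj} remains open for threefolds in general. Our method needs effective divisors that are not big, so it says nothing in Picard number $1$. We also do not know whether $c_3(X)$ is always a multiple of $o_X$.

\begin{convention}
We work over $\C$. A {\sl Calabi--Yau threefold\/} is a smooth projective simply connected threefold with trivial canonical bundle. For such a threefold $X$, one has $A^1(X)=H^2(X,\QQ)$.

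The groups $A^i(X)$, $A_j(X)$ and $H^k(X)$ have rational coefficients. A {\sl surface\/} in a threefold is a prime divisor. A {\sl fibration\/} of a threefold $X$ is a surjective morphism $\pi\colon X\to B$ with connected fibres, where $B$ is a normal projective variety of dimension $1$ or $2$. A surface $E\subset X$ is {\sl vertical\/} if $\pi(E)\not=B$.
\end{convention}

\section{Preliminaries}

\subsection{Constant cycle surfaces}

\begin{definition}
Let $X$ be a smooth projective threefold and let $o\in A^3(X)$. A surface $E\subset X$ is {\em constant of class $o$\/} if $[x]=o$ for all $x\in E$. We say that $X$ has {\em property (P)\/} if, for some $o$, the constant surfaces of class $o$ span $A^1(X)$.
\end{definition}

It is enough to check the equality $[x]=o$ on a dense open subset of $E$, because $0$--cycles on a resolution of $E$ can be moved into any such subset.

\begin{lemma}\label{P}
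(i) If $X$ has property (P), then $A^1(X)\cdot A^2(X)=\QQ\, o$.

\noindent
(ii) Let $X\dashrightarrow X^\prime$ be a birational map of smooth projective threefolds that is an isomorphism in codimension $1$. Then $X$ has property (P) if and only if $X^\prime$ does.
\end{lemma}

\begin{proof}
The product of a surface $E$ with a $1$--cycle is represented by a $0$--cycle on $E$, which gives (i). In (ii), strict transform identifies $A^1(X)$ with $A^1(X^\prime)$. The birational map also induces an isomorphism $A^3(X)\cong A^3(X^\prime)$, which matches the classes of points in the common open subset. This open subset meets every surface.
\end{proof}

\subsection{Representable surfaces}

\begin{definition}
A projective surface $E$ is {\em representable\/} if, for a resolution $\wt E\to E$, the Albanese map
\[ A_0(\wt E)_{\deg 0}\ \to\ \alb(\wt E)\otimes\QQ \]
is an isomorphism.
\end{definition}

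This is a birational property of $E$.

\begin{theorem}[Bloch--Kas--Lieberman \cite{BKL}]\label{bkl}
A smooth projective surface with $p_g=0$ that is not of general type is representable. In particular, uniruled surfaces are representable.
\end{theorem}

\begin{remark}
The recent preprint \cite{OAI} removes the condition on the Kodaira dimension. We will not need this.
\end{remark}

\subsection{Minimal models}

\begin{theorem}\label{mmp}
Let $D$ be a surface in a Calabi--Yau threefold $X$, and assume that $D$ is not uniruled. Then there is a sequence of flops $X\dashrightarrow X^\prime$, with $X^\prime$ a Calabi--Yau threefold, such that the strict transform of $D$ is semiample.
\end{theorem}

\begin{proof}
Run the minimal model program for the klt pair $(X,\epsilon D)$, with $\epsilon>0$ small. A divisorial contraction would contract a surface covered by rational curves that are negative on $D$. This surface would be $D$, which is excluded. Hence all steps are flops. They terminate \cite[Chapter 6]{KM} and preserve smoothness \cite{Kol}. At the end the strict transform of $D$ is nef, and so it is semiample by log abundance \cite{KMM}.
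\end{proof}

\subsection{Rational curves on $K3$ surfaces}

Let $S$ be a projective $K3$ surface and $\beta\not=0$ an effective curve class. The moduli space of stable maps $\Mb_{0,k}(S,\beta)$ has a reduced virtual class of dimension $k$ \cite{MP}. Let $N(\beta)$ be its degree when $k=0$. By the divisor equation,
\begin{equation}\label{sweep}
\ev_\ast[\Mb_{0,1}(S,\beta)]^{\red}=N(\beta)\,\beta\ \ \ \hbox{in}\ H^2(S)\ .
\end{equation}

\begin{theorem}[Klemm--Maulik--Pandharipande--Scheidegger \cite{KMPS}]\label{yz}
Define integers $y(n)$ by
\[ \sum_{n\in\ZZ} y(n)q^n=q^{-1}\prod_{j\ge 1}(1-q^j)^{-24}\ .\]
Then
\[ N(\beta)=\sum_{k\mid\beta}k^{-3}\,y\bigl(\beta^2/2k^2\bigr)\ .\]
\end{theorem}

The sequence $y(n)$ is non--negative and non--decreasing, and $y(n)$ is asymptotic to a positive constant times $n^{-27/4}e^{4\pi\sqrt n}$ \cite{RZ}. It follows that $N(\beta)\ge 0$ for all $\beta$, and that there are absolute constants $c_1,c_2>0$ with
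\begin{equation}\label{asymp}
c_1\, n^{-27/4}e^{4\pi\sqrt n}\ \le\ N(\beta)\ \le\ c_2\, n^{-27/4}e^{4\pi\sqrt n}\ \ \ \hbox{whenever}\ \beta^2=2n>0\ .
\end{equation}

\subsection{Reduced classes in families}

\begin{notation}\label{fam}
Let $B$ be a smooth projective curve, and let $p\colon\Ss\to B$ be a smooth proper family of $K3$ surfaces $S_b$, where $\Ss$ is an algebraic space. Let $L$ be a line bundle on $\Ss$ that is nef on all fibres and ample on the general fibre. Given $m\ge 1$, we write
\[ M_k:=\Mb_{0,k}(\Ss/B,mL) \]
for the stack of $k$--pointed genus $0$ stable maps to the fibres of $p$ with class $mL$.
\end{notation}

The stack $M_k$ is a proper Deligne--Mumford stack. (It is of finite type because $L$ is ample on all but finitely many fibres, and every fibre is projective.)

A {\em splitting\/} is a pair $(b,\beta_1)$, with $b\in B$ and $\beta_1\in\pic(S_b)$, such that $\beta_1$ and $\beta_2:=mL-\beta_1$ are effective or zero. We regard splittings as points of the relative Picard space $\pic(\Ss/B)$.

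\begin{proposition}[Pandharipande--Yin \cite{PY}]\label{split}
The stack $M_k$ carries a reduced virtual class $[M_k]^{\red}\in A_{k+1}(M_k)$ with the following properties.

\noindent
(i) It restricts to the reduced virtual class on each fibre, and it is compatible with forgetting markings.

\noindent
(ii) Let $I\vert J$ be a partition of $\{1,2,3,4\}$ into two pairs. Intersect $[M_4]^{\red}$ with the pullback of the corresponding boundary point of $\Mb_{0,4}$. The result is a finite sum of terms, indexed by the connected components of the set of splittings. Each term lives on the space of maps obtained by gluing a curve of class $\beta_1$ with markings $I$ to a curve of class $\beta_2$ with markings $J$. It is compatible with forgetting a marking on a side of non--zero class.

\noindent
(iii) If $\beta_1=0$ or $\beta_2=0$, the term is $[M_3]^{\red}$. If $(b,\beta_1)$ is an isolated point of $\pic(\Ss/B)$, of length $\nu$, the term is
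\[ \nu\,\Delta_{S_b}^!\Bigl([\Mb_{0,3}(S_b,\beta_1)]^{\red}\times[\Mb_{0,3}(S_b,\beta_2)]^{\red}\Bigr)\ .\]
\end{proposition}

\begin{proof}
These are the properties behind the WDVV relation of \cite{PY}. Since the last formula is important for us, we recall how it arises.

Let $P$ be the derived relative Picard space. Its tangent complex over $B$ is the pullback of $R^2p_\ast\OO_\Ss[-1]$, so $P$ is \'etale locally the derived zero locus of one function on $B$. At an isolated point, $P$ is therefore an ordinary scheme of length $\nu$. By \cite[Section 4]{STV}, the assignment $(f\colon C\to S_b)\mapsto\det Rf_\ast\OO_C$ defines a quasi--smooth morphism from the derived stack of non--constant stable maps to $P$. Its fibres over points carry the reduced classes of the surfaces $S_b$. The class $[M_k]^{\red}$ is the virtual class of its base change along the section $L^{\otimes m}\colon B\to P$.

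Points (i), (ii) and the first formula of (iii) follow from base change for virtual classes \cite{Kha}, as in ordinary Gromov--Witten theory. Gluing two curves at a point multiplies their determinants. So when $\beta_1$ and $\beta_2$ are non--zero, the space of glued maps is quasi--smooth over the space of pairs $(A_1,A_2)\in P\times_BP$ with $A_1\otimes A_2=L^{\otimes m}$. This space of pairs is isomorphic to $P$. Over an isolated point, the virtual class is thus $\nu$ times that of the fibre, which is the asserted formula.
\end{proof}

\section{A Lefschetz argument}\label{slef}

\begin{theorem}\label{lef}
Let $X$ be a smooth projective threefold with $H^1(X)=0$. Assume that there is an effective ample divisor on $X$ all of whose components are representable. Then there is a class $o\in A^3(X)$ such that every representable surface in $X$ is constant of class $o$.
\end{theorem}

\begin{proof}
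Let $H$ be the given ample divisor and let $E$ be any representable surface. The divisor $kH+E$ is ample for large $k$. Let $W$ be its support. It suffices to show that all points of $W$ have the same class in $A^3(X)$.

The complement $X\setminus W$ is a smooth affine threefold, so its compactly supported cohomology vanishes in degrees $\le 2$. Hence $W$ is connected and
\[ H^1(W)=H^1(X)=0\ .\]
Let $W_0$ be the disjoint union of resolutions of the components of $W$. Let $W_1$ be a smooth projective scheme surjecting onto $W_0\times_WW_0$, with projections $r,s\colon W_1\to W_0$. The weight spectral sequence of a proper hypercovering \cite[Section 8]{Del3} gives
\[ \ker\bigl(r^\ast-s^\ast\colon H^1(W_0)\to H^1(W_1)\bigr)=\hbox{Gr}^{\rm weight}_1H^1(W)=0\ .\]
Dually, the homomorphism
\[ r_\ast-s_\ast\colon\ \ \alb(W_1)\ \to\ \alb(W_0) \]
is surjective. (The Albanese variety of a disjoint union is the product of those of its components.)

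Now let $z$ be a $0$--cycle of degree $0$ on a component of $W_0$. There is a $0$--cycle $z^\prime$ on $W_1$, of degree $0$ on each component, such that $z$ and $r_\ast z^\prime-s_\ast z^\prime$ have the same image in $\alb(W_0)$. The components of $W_0$ are representable, so
\[ z=r_\ast z^\prime-s_\ast z^\prime\ \ \ \hbox{in}\ A_0(W_0)\ .\]
The maps $r$ and $s$ agree after composition with $W_0\to X$, and so $z$ maps to zero in $A^3(X)$. Thus every component of $W$ is constant. Since $W$ is connected, all components have the same class.
\end{proof}

\section{Fibrations}\label{sfib}

This section deals with the fibrations that provide no input for theorem \ref{lef}.

\subsection{Pencils}

\begin{theorem}\label{pencil}
Let $X$ be a Calabi--Yau threefold with a fibration $\pi\colon X\to\PP^1$. If no vertical surface is uniruled, then $X$ has property (P).
\end{theorem}

We begin by describing such pencils.

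\begin{lemma}\label{mild}
Let $\pi$ be as in theorem \ref{pencil}. There exist a finite cover $B\to\PP^1$, a smooth proper family of $K3$ surfaces $p\colon\Ss\to B$, and a morphism $\mu\colon\Ss\to X$ over $\PP^1$ that maps the general fibre of $p$ isomorphically onto a fibre of $\pi$. The period map of $p$ is not constant.
\end{lemma}

\begin{proof}
Let $G$ be a component of a fibre, and let $g\colon\wt G\to G$ be the minimal resolution of its normalization. By adjunction,
\[ K_{\wt G}=g^\ast(G\vert_G)-Z\ ,\]
where $Z$ is effective, and $Z=0$ only if $G$ is normal with du Val singularities. Moreover, $-G\vert_G$ is $\QQ$--linearly equivalent to an effective divisor, which is non--zero if the fibre is reducible. Since $G$ is not uniruled, $-K_{\wt G}$ cannot be $\QQ$--linearly equivalent to a non--zero effective divisor. It follows that every fibre has the form $\pi^\ast(t)=m_tG_t$, where $G_t$ is an irreducible surface with du Val singularities.

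The orbifold fundamental group of $\PP^1$ with multiplicities $m_t$ is a quotient of $\pi_1(X)$, and so it is trivial. In particular, there are at most two multiple fibres.

After a local base change of order $m_t$ and normalization, the total space is \'etale over $X$ and the special fibre is reduced with du Val singularities. By \cite{Art}, these singularities can be resolved simultaneously after a further base change. This gives a cover $B\to\PP^1$, of degree $e$ say, a smooth proper family $p\colon\Ss\to B$, and the morphism $\mu$.

The general fibre of $\pi$ has trivial canonical bundle. Suppose it is an abelian surface. Then all fibres of $p$ are complex tori, which contain no rational curves, so there were no singularities to resolve. The local monodromy of $\pi$ at $t$ then has order dividing $m_t$. The monodromy representation factors through the orbifold fundamental group, and so it is trivial. The global invariant cycle theorem \cite{Del2} gives $H^1(X)\not=0$, a contradiction. Hence the fibres of $p$ are $K3$ surfaces.

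Finally, $K_\Ss$ is the ramification divisor of $\mu$. Comparing with the Hurwitz formula for $B\to\PP^1$, we find
\[ \deg p_\ast\omega_{\Ss/B}=e\Bigl(2-\sum_t\bigl(1-\frac{1}{m_t}\bigr)\Bigr)>0\ .\]
So the Hodge bundle is not flat, and the period map is not constant.
\end{proof}

\begin{proof}[Proof of theorem \ref{pencil}]
Let $F\in A^1(X)$ be the class of a fibre, and put
\[ o:=\frac{1}{24}\,c_2(X)\cdot F\ \ \in A^3(X)\ .\]
By \cite{BV}, a point lying on a rational curve in a smooth fibre of $\pi$ has class $o$. Fix an ample divisor $H$ on $X$. We will show that $H$ is a linear combination of constant surfaces of class $o$. Since ample classes span $A^1(X)$, this proves the theorem.

Take $p\colon\Ss\to B$ and $\mu$ as in lemma \ref{mild}, and let $e$ be the degree of $B\to\PP^1$. We use notation \ref{fam} with $L:=\mu^\ast H$. On a fibre, write $L^2=2l$ and $N_m:=N(mL)>0$. Consider the divisor class
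\[ R_m:=\ev_\ast[M_1]^{\red} \]
on $\Ss$. By (\ref{sweep}), it restricts to $N_m\,mL$ on each fibre. As the fibres are simply connected, the kernel of $H^2(\Ss)\to H^2(S_b)$ is spanned by the class $f$ of a fibre. So there is a rational number $a_m$ with
\begin{equation}\label{am}
R_m=N_m\,(mL+a_mf)\ \ \ \hbox{in}\ H^2(\Ss)\ ,
\end{equation}
and consequently
\begin{equation}\label{push}
\mu_\ast R_m=N_m\,(em\,H+a_mF)\ \ \ \hbox{in}\ A^1(X)\ .
\end{equation}

The image of $M_1$ in $X$ is a closed subset swept out by a bounded family of rational curves in fibres of $\pi$. It is not all of $X$, and by assumption it contains no vertical surface. Hence each of its $2$--dimensional components has its general point on a rational curve in a smooth fibre, and is constant of class $o$. The class (\ref{push}) is a linear combination of these components. It therefore suffices to prove that $a_m/m$ is not independent of $m$. We will show that
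\begin{equation}\label{goal}
\lim_{m\to\infty}\frac{a_m}{m}=+\infty\ .
\end{equation}

To compute $a_m$, we pair $R_m$ with a suitable class in $H^4(\Ss)$. The classes that remain of type $(1,1)$ along $B$ form a local subsystem of $R^2p_\ast\QQ$. It contains $L$, and so it is non--degenerate. Let $\TT$ be its orthogonal complement. For $\beta\in H^2(S_b,\RR)$, let $\xi(\beta)$ be the component of $\beta$ in $\TT_b\otimes\RR$.

The projector $\xi$ is a global section of $R^2p_\ast\QQ\otimes\TT$. Since $B$ is a curve and $R^1p_\ast\QQ=0$, this section lifts to a class
\[ u\in H^2(\Ss,p^\ast\TT)\ .\]
By construction, the integral of $u$ over a curve of class $\beta$ in a fibre is $\xi(\beta)$. Using the cup product and the intersection form on $\TT$, we define
\[ \kappa:=(u,u)\ \ \in H^4(\Ss)\ .\]
The degree of $\kappa$ on a fibre is $\rk\TT>0$. So (\ref{am}) gives
\begin{equation}\label{kappa}
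\frac{\kappa\cdot R_m}{mN_m}=\kappa\cdot L+\frac{a_m}{m}\,\rk\TT\ .
\end{equation}

A splitting $(b,\beta_1)$ with $\xi(\beta_1)\not=0$ is an isolated point of $\pic(\Ss/B)$. Let $\nu\ge1$ be its length, and define the weight
\[ w(b,\beta_1):=\nu\,N(\beta_1)\,N(\beta_2)\,(\beta_1\cdot\beta_2)\ .\]

\begin{claim}\label{wdvv}
We have
\[ \kappa\cdot R_m=\frac12\sum_{(b,\beta_1)}w(b,\beta_1)\,\bigl(-\xi(\beta_1)^2\bigr)\ ,\]
where the sum runs over the splittings with $\xi(\beta_1)\not=0$. All terms of this sum are non--negative.
\end{claim}

To prove the claim, consider the class
\[ \Theta:=(\ev_1^\ast u,\ev_2^\ast u)\cdot\ev_3^\ast L\cdot\ev_4^\ast L\ \ \in H^8(M_4)\ .\]
The boundary points $12\vert34$ and $13\vert24$ of $\Mb_{0,4}\cong\PP^1$ are homologous. Hence $\Theta$ has the same integral over the two corresponding cycles of proposition \ref{split}(ii). We compute both integrals term by term. Put $d_i:=L\cdot\beta_i$ and $d:=d_1+d_2=2lm$.

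We use the divisor equation. Forgetting a marking on a side of class $\beta_i\not=0$ replaces an insertion $L$ by the number $d_i$, and an insertion $u$ by the vector $\xi(\beta_i)$. Note that $\xi(mL)=0$, so $\xi(\beta_2)=-\xi(\beta_1)$.

First consider the terms with $\xi(\beta_1)=0$. Such a term vanishes as soon as one of the markings $1,2$ lies on a side of non--zero class. The only exception is the term of $12\vert34$ with $\beta_1=0$, which contributes
\[ \int_{[M_3]^{\red}}\ev_1^\ast\kappa\cdot\ev_2^\ast L\cdot\ev_3^\ast L=d^2\,\kappa\cdot R_m\ .\]
Next consider a splitting with $\xi:=\xi(\beta_1)\not=0$ and weight $w$. By proposition \ref{split}(iii) and (\ref{sweep}), it contributes $w\,\xi^2d_2^2$ to $12\vert34$, and $-w\,\xi^2d_1d_2$ to $13\vert24$. Equating the two integrals, we get
\[ d^2\,\kappa\cdot R_m=\sum w\,(-\xi^2)\,(d_2^2+d_1d_2)=d\sum w\,(-\xi^2)\,d_2\ .\]
Exchanging $\beta_1$ and $\beta_2$ preserves $w$ and $\xi^2$, so we may replace $d_2$ by $d/2$ in the last sum. This gives the formula.

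As for the signs, write $\beta_1=xL+\eta$ with $\eta\cdot L=0$. Since $L$ is nef, we have $0\le x\le m$. The classes $\eta$ and $\xi$ are of type $(1,1)$ and orthogonal to $L$, so $\eta^2\le0$ and $\xi^2\le0$ by the Hodge index theorem. Hence
\begin{equation}\label{prod}
\beta_1\cdot\beta_2=2l\,x(m-x)-\eta^2\ \ge\ 0\ .
\end{equation}
The numbers $N(\beta_i)$ are non--negative by theorem \ref{yz}. This proves claim \ref{wdvv}.

\begin{claim}\label{growth}
There are constants $c>0$ and $Q_0$, independent of $m$, with the following property. Whenever $Q_0\le Q\le m/4$, the splittings $\beta_1=xL+\eta$ with $Q\le x<2Q$ contribute at least $c\,mN_m$ to the sum of claim \ref{wdvv}.
\end{claim}

We produce enough splittings by Green's argument \cite[Section 5]{CHM}. Trivialize $R^2p_\ast\ZZ$ over a small disc $U\subset B$, with fibre a lattice $\Lambda$ of rank $22$. Let $\sigma(b)\in\TT\otimes\C$ be a holomorphic generator of $H^{2,0}(S_b)$. The period map is not constant, so there is a point $b_0\in U$ with $\sigma^\prime(b_0)\notin\C\,\sigma(b_0)$. Since $\sigma^\prime\cdot\sigma=0$, the vector $\sigma^\prime(b_0)$ does not lie in the span of $\sigma(b_0)$ and $\bar\sigma(b_0)$ either. Hence there is a vector $\xi_0\in\TT\otimes\RR$ with
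\[ \xi_0\cdot\sigma(b_0)=0\ ,\ \ \ \xi_0\cdot\sigma^\prime(b_0)\not=0\ .\]
By the Hodge index theorem, $\xi_0^2<0$. For every $\xi$ close to $\xi_0$, the holomorphic function $b\mapsto\xi\cdot\sigma(b)$ has a zero in $U$. We can therefore fix a small open ball $\Omega$ around $\xi_0$ in the $21$--dimensional space $L^\perp\subset\Lambda\otimes\RR$, such that for all $\eta\in\Omega$ we have
\[ \xi(\eta)^2\le\tfrac12\,\xi_0^2\ ,\ \ \ \hbox{and}\ \ \eta\cdot\sigma(b)=0\ \hbox{for some}\ b\in U\ .\]

Consider the set
\[ \Lambda_Q:=\bigl\{\,xL+\eta\in\Lambda\ \ \big\vert\ \ Q\le x<2Q\ ,\ \eta\in\sqrt Q\,\Omega\,\bigr\}\ .\]
In the following estimates $Q$ is large and $Q\le m/4$. The constants implied by $\gg$ and $O(\cdot)$ do not depend on $Q$ or $m$. Counting lattice points in the product of an interval and a $21$--dimensional ball, we find
\begin{equation}\label{e1}
\#\Lambda_Q\ \gg\ Q\cdot Q^{21/2}\ .
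\end{equation}

Let $\beta_1=xL+\eta\in\Lambda_Q$. It is of type $(1,1)$ on some fibre $S_b$ with $b\in U$. Put $n_i:=\beta_i^2/2$. Since $\eta^2=O(Q)$ and $m-x\ge m/2\ge 2Q$, we have
\[ \sqrt{n_1}=\sqrt l\,x+O(1)\ ,\ \ \ \sqrt{n_2}=\sqrt l\,(m-x)+O(1)\ .\]
In particular, $\beta_1$ and $\beta_2$ have positive square and positive degree, so they are effective by Riemann--Roch. Thus $(b,\beta_1)$ is a splitting with $\xi(\beta_1)\not=0$, and distinct elements of $\Lambda_Q$ give distinct splittings. By (\ref{asymp}),
\begin{equation}\label{e2}
N(\beta_1)N(\beta_2)\ \gg\ Q^{-27/2}\,m^{-27/2}\,e^{4\pi\sqrt l\,m}\ \gg\ Q^{-27/2}\,N_m\ .
\end{equation}
By (\ref{prod}) and the choice of $\Omega$,
\begin{equation}\label{e3}
\beta_1\cdot\beta_2\ \gg\ Qm\ ,\ \ \ -\xi(\beta_1)^2\ \gg\ Q\ .
\end{equation}
Combining (\ref{e1}), (\ref{e2}) and (\ref{e3}), we see that the total contribution of these splittings is
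\[ \gg\ Q^{23/2}\cdot Q^{-27/2}N_m\cdot Qm\cdot Q\ =\ mN_m\ .\]
The other splittings contribute non--negatively, so claim \ref{growth} is proven.

Now let $Q$ run through the powers of $2$ between $Q_0$ and $m/4$. The corresponding ranges of $x$ are disjoint, so the two claims give
\[ \kappa\cdot R_m\ \gg\ mN_m\log m\ \ \ \hbox{for large}\ m\ .\]
In view of (\ref{kappa}), this proves (\ref{goal}), and with it theorem \ref{pencil}.
\end{proof}

\subsection{Genus one fibrations}

\begin{corollary}\label{fib}
Let $X$ be a Calabi--Yau threefold with a fibration $\pi\colon X\to B$. If no vertical surface is representable, then $X$ has property (P).
\end{corollary}

\begin{proof}
By theorem \ref{bkl}, no vertical surface is uniruled. If $B$ is a curve, then $B=\PP^1$ and theorem \ref{pencil} applies. So let $B$ be a surface. The general fibre of $\pi$ is then a curve of genus $1$. We will show that $B$ admits a non--constant morphism to a curve. The Stein factorization of the composition is then a pencil on $X$ whose vertical surfaces are vertical for $\pi$, and theorem \ref{pencil} applies again.

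We first check that $\pi$ is smooth outside finitely many fibres. The preimage of a general very ample curve in $B$ is a smooth elliptic surface whose canonical bundle is pulled back from the base. Its fibres contain no rational curves, since these would sweep out a uniruled vertical surface. By Kodaira's classification, each fibre has the form $kC$ with $C$ a smooth curve of genus $1$. The normal bundle of $C$ has order exactly $k$ \cite[Lemma III.8.3]{BHPV}, and it is trivial by adjunction. So $k=1$. It follows that there is a smooth open subset $B^\circ\subset B$, with finite complement, over which $\pi$ is smooth.

The $j$--invariant is a regular function on $B^\circ$, hence constant. The monodromy group of $R^1\pi_\ast\ZZ$ on $B^\circ$ is therefore cyclic of order $r\in\{1,2,3,4,6\}$, and it acts faithfully on the $1$--form of the fibre. Let $S^\circ\to B^\circ$ be the \'etale cover trivializing the monodromy, let $S$ be the normalization of $B$ in $S^\circ$, and let $g$ generate the Galois group. Dividing the $3$--form of $X$ by a flat fibrewise $1$--form, we obtain a nowhere vanishing $2$--form on $S^\circ$. The automorphism $g$ multiplies it by a primitive $r$--th root of unity.

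The surface $B$ has klt singularities \cite[Theorem 0.2]{Amb}, and hence so does $S$. As $K_S$ is trivial, $S$ is either a $K3$ surface with du Val singularities or an abelian surface.

In the first case, $S$ contains a rational curve. Pulling back $\pi$ to its normalization, we get an elliptic surface over $\PP^1$ with trivial monodromy. A relatively minimal model has only smooth fibres and multiples of smooth fibres. It thus has $\chi(\OO)=0$, and $p_g=0$ by the canonical bundle formula. This elliptic surface dominates a vertical surface in $X$, which is then representable by theorem \ref{bkl}. This contradicts our assumption.

So $S$ is an abelian surface. Since $H^1(B)\subset H^1(X)=0$, the linear part of $g$ does not have the eigenvalue $1$. Hence $r>1$ and $g$ has a fixed point, which we take as the origin. The non--trivial powers of $g$ have finitely many fixed points, so both eigenvalues of $g$ on the tangent space are primitive $r$--th roots of unity. We saw that their product is one as well. This forces $r=3$, with $g$ acting as a scalar $\zeta$. The lattice of $S$ is then a free $\ZZ[\zeta]$--module, so $S$ is the square of the elliptic curve $C_\zeta:=\C/\ZZ[\zeta]$. The first projection induces the required morphism
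\[ B=S/\langle g\rangle\ \to\ C_\zeta/\langle\zeta\rangle\cong\PP^1\ .\qedhere \]
\end{proof}

\section{Main result}

\begin{theorem}\label{main}
Let $X$ be a Calabi--Yau threefold of Picard number at least $2$, and assume that $\eff(X)$ is generated by its extremal rays. Then $X$ has property (P). In particular, there is a class $o_X\in A^3(X)$ of degree $1$ such that
\[ A^1(X)\cdot A^2(X)=\QQ\,o_X\ .\]
The assumption on $\eff(X)$ is satisfied if $X$ is a Mori dream space.
\end{theorem}

\begin{proof}
The effective cone of a Mori dream space is generated by finitely many effective divisors \cite{HK}. This gives the last assertion. By lemma \ref{P}(i), it remains to prove property (P). We distinguish two cases.

Suppose first that every extremal ray of $\eff(X)$ contains a representable surface. These surfaces then generate $\eff(X)$. In particular they span $A^1(X)$, and some combination of them with positive integer coefficients is ample. By theorem \ref{lef}, they are all constant of the same class. So $X$ has property (P).

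Suppose next that some extremal ray $R$ contains no representable surface. By extremality, all components of an effective divisor with class in $R$ have their class in $R$. So $R$ contains a surface $D$, and $D$ is not uniruled. Moreover $D$ is not big: big classes lie in the interior of $\eff(X)$, and this cone has dimension at least $2$.

Flops identify the effective cones and do not change the birational type of surfaces. By theorem \ref{mmp} and lemma \ref{P}(ii), we may therefore assume that $D$ is semiample. Since $D$ is neither zero nor big, a multiple of $D$ defines a fibration $\pi\colon X\to B$, and this multiple is the pullback of an ample divisor $A$ on $B$.

Let $E$ be a vertical surface. For large $k$, some member of $\vert kA\vert$ contains $\pi(E)$. Then $E$ is a component of an effective divisor with class in $R$, and so the class of $E$ lies in $R$. Hence no vertical surface is representable, and corollary \ref{fib} shows that $X$ has property (P).
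\end{proof}

\section{Some corollaries}

\begin{corollary}\label{cor}
Let $X$ be as in theorem \ref{main}. There is a point $x_0\in X$ with the following properties.

\noindent
(i) Every point on a rational curve in $X$ is rationally equivalent to $x_0$.

\noindent
(ii) For every divisor $D$ and every $1$--cycle $C$, one has $D\cdot C=\deg(D\cdot C)\,[x_0]$ in $CH_0(X)$.
\end{corollary}

\begin{proof}
Take $x_0$ on a constant surface of class $o_X$. These surfaces span $A^1(X)$, so every curve in $X$ meets one of them. All points of a rational curve have the same class, and so (i) holds in $A^3(X)$. By theorem \ref{main}, so does (ii). Both statements hold integrally because $CH_0(X)$ is torsion--free, by Roitman's theorem \cite{Roi}.
\end{proof}

In Picard number $2$, the hypothesis is particularly easy to check:

\begin{corollary}
Let $X$ be a Calabi--Yau threefold of Picard number $2$. Assume that $X$ contains two non--proportional effective divisors that are not big. Then conjecture \ref{conj} holds for $X$.
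\end{corollary}

\begin{proof}
The two divisors lie on the boundary of the two--dimensional cone $\eff(X)$, and so they span its two extremal rays.
\end{proof}

It is also enough to check the hypothesis on a very general deformation:

\begin{corollary}
Let $\XX\to T$ be a smooth projective family of Calabi--Yau threefolds over an irreducible variety. If the very general fibre satisfies the hypotheses of theorem \ref{main}, then every fibre has property (P), and so satisfies conjecture \ref{conj}.
\end{corollary}

\begin{proof}
Let $H$ be a relatively ample divisor. A very general fibre is isomorphic, as an abstract scheme, to the geometric generic fibre. So the latter has property (P), necessarily with $o=H^3/\deg(H^3)$. Choose finitely many constant surfaces of class $o$ spanning its rational Picard group, and specialize them to a given fibre $X_t$. The limits are effective divisors whose classes span $H^2(X_t)=A^1(X_t)$. Each point of a limit is the specialization of a point of class $o$. Specialization respects rational equivalence and intersection products, so this point has class $H^3/\deg(H^3)$ in $A^3(X_t)$.
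\end{proof}

\end{document}
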